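# An Entropic Positive Mass Theorem for Causal Variational Principles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A scalar curvature for causal variational principles is defined through the entropy and the Fisher information of the Lagrangian. It is proved that an asymptotically flat space on which this curvature is non-negative has non-negative mass, and that the mass vanishes only for the Gaussian vacuum. The theorem holds at a fixed range of the Lagrangian, in all dimensions $n\ge3$, and without a minimality assumption. It rests on a sharp lower bound for conditional entropy on manifolds which dominate a torus. For Lagrangians built from a Riemannian metric, one recovers scalar curvature and the ADM mass. This yields a short proof of the Geroch conjecture and of the Riemannian positive mass inequality in all dimensions, using neither spinors nor the regularity theory of minimal hypersurfaces. It also extends the positivity of the Brown–York mass to nonlocal fill-ins.

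**Contents.** 1. Introduction. 2. Preliminaries. 3. A Sharp Entropy Inequality. 4. Curvature near the Vacuum. 5. A Positive Mass Theorem at Finite Range. 6. Rigidity. 7. Example: Riemannian Manifolds.

## 1. Introduction

In the theory of causal fermion systems, space carries no prescribed metric. It is the support $N$ of a measure $\mu$, and its geometry must be read off from a symmetric function $\mathcal L(x,y)\ge0$ of microscopic range, the *Lagrangian*. A *causal variational principle* asks for critical measures of the action $\iint\mathcal L\,d\mu\,d\mu$. After normalization, the scalar part of its Euler–Lagrange equations is
$$\int_N\mathcal L(x,y)\,d\mu(y)=1\qquad\text{for all }x\in N. \tag{1.1}$$

Finster and Platzer [FP] defined a total mass in this setting and proved its positivity under a local energy condition. Finster and Kamran [FK] derived positivity from the assumption that the vacuum is a minimizer. They also introduced a quasilocal mass and a synthetic scalar curvature, and they compared their notions with the ADM mass, the Brown–York mass and scalar curvature in linearized gravity. Another synthetic scalar curvature was proposed in [FGK]. These works leave open whether the positive mass theorem of general relativity itself has a counterpart at finite range. Such a theorem should deduce the sign of the mass from the sign of a local curvature, characterize the vacuum, and have the nonlinear Riemannian statement as its limit.

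We prove a theorem of this kind. By (1.1), each $\mathcal L(x,\cdot)\mu$ is a probability measure. These measures induce on $N$ the *Fisher metric*
$$J=4\int_N d_x\sqrt{\mathcal L}\otimes d_x\sqrt{\mathcal L}\;d\mu(y).$$
With $n=\dim N$, we define the *entropic scalar curvature* by
$$\kappa(x)=\frac n2\log(2\pi e)+\int_N\mathcal L(x,y)\log\mathcal L(x,y)\,d\mu(y)+\log\frac{d\mu}{d\mathrm{vol}_J}(x), \tag{1.2}$$
and set $\kappa=+\infty$ where $J$ degenerates. No second derivatives of $\mathcal L$ occur. The curvature vanishes for the *Gaussian vacuum*, that is, $\mathbb R^n$ with Lebesgue measure and $\mathcal L=(2\pi)^{-n/2}e^{-|x-y|^2/2}$.

Our main result states that for an asymptotically flat space with total mass $\mathfrak M$,
$$\kappa\ge0\quad\Longrightarrow\quad\mathfrak M\ge0,\qquad\text{with equality only for the Gaussian vacuum}$$
(Theorems 5.4 and 6.1). Inside a compact region, the topology and the smooth positive Lagrangian are arbitrary. In particular, $\mathcal L$ need not come from a distance function.

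For the Lagrangian $e^{-d_g^2/2\delta^2}$ of a Riemannian metric, $\kappa=\frac12\delta^2\,\mathrm{scal}_g+o(\delta^2)$, and $\mathfrak M$ is a multiple of the ADM mass (Section 7.1). The classical positive mass inequality follows (Corollary 7.2). Moreover, a region with negative Brown–York mass cannot be filled by any nonlocal space of small range with $\kappa>0$ (Theorem 7.3).

The key is an inequality in information theory (Theorem 3.1). A point of a manifold which dominates the $n$-torus is observed through an arbitrary noisy channel. Then, for suitable priors, the remaining entropy relative to the Fisher volume is at least $\frac n2\log(2\pi e)$, up to an arbitrarily small error. For priors on $\mathbb R^n$, bounds of this type go back to Stam and Efroimovich [St, ALPC]. In our situation the metric and the topology are unknown. We therefore add weak Gaussian observations of well-chosen functions $f$. Each of them stretches the metric by a multiple of $df^2$, and the Cramér–Rao inequality shows that the information gained pays for the volume created. The process continues until the metric is almost flat on the support of some prior.

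Adaptive Gaussian observation is the idea behind Eldan's stochastic localization [E]. Extremal maps to tori were used by Burago and Ivanov [BI]. The transport step adapts Cordero-Erausquin's proof of the logarithmic Sobolev inequality [C2], and the passage from mass to tori follows Lohkamp [L1]. The classical theorem is due to Schoen and Yau [SY1] and Witten [W]; for higher dimensions without spin see [SY2, L2, BHHSZ, BW]. Relations between scalar curvature, entropy and Gaussian kernels appear in [Pe, CK, FHS, H]. At a fixed scale, a sharp torus theorem for ball volumes is known for surfaces [CV], and positive mass theorems for certain graphs are given in [HMZ].

Our curvature and mass are not those defined in [FK]. The Gaussian form of the vacuum is essential, since every other translation invariant Lagrangian has constant negative $\kappa$ by Stam's inequality. We make no claim about the specific Lagrangian of regularized Dirac seas, or about a Penrose inequality.

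After the preliminaries (Section 2), we prove the entropy inequality (Section 3) and expand the curvature near the vacuum (Section 4). Positivity and rigidity follow (Sections 5 and 6). The last section treats Riemannian manifolds (Section 7).

## 2. Preliminaries

We write $c_n=\frac n2\log(2\pi e)$ and denote the standard Gaussian density by $\gamma$. For vector-valued maps, $|df|$ is the Hilbert–Schmidt norm.

### 2.1. Spaces

A *space* is a triple $(N,\mu,\mathcal L)$ satisfying (1.1), with $N$ a smooth $n$-manifold. It is determined by the symmetric measure $P=\mathcal L\,\mu\otimes\mu$, whose marginal is $\mu$. Conversely, a symmetric measure $P$ defines a space in this way. Multiplying $P$ by a constant does not change $\kappa$.

We always assume *Gaussian bounds*. This means that for a background metric $g_0$ of bounded geometry, with distance $d$ and volume $\mathrm{vol}_0$,
$$P=Q^2\,\mathrm{vol}_0\otimes\mathrm{vol}_0,\qquad|\nabla^kQ|\le C_ke^{-cd^2}\ \ (k\ge0),\qquad Q\ge c\ \text{ where }d\le c. \tag{2.1}$$

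### 2.2. Periodic Channels

Let $X$ be a closed connected $n$-manifold. Let $F:X\to\mathbb R^n/\mathbb Z^n$ be a smooth map which is not homotopic to a non-surjective map, for example a map of non-zero degree. We denote the induced $\mathbb Z^n$-cover by $\tilde X$ and the lifted map again by $F$. A map $f:\tilde X\to\mathbb R^n$ has *period* $a$ if $f(x+k)=f(x)+ak$ for all $k\in\mathbb Z^n$.

**Definition 2.1.** A *periodic channel* is a $\mathbb Z^n$-equivariant family $(p_x)_{x\in\tilde X}$ of probability measures on $\mathcal Y=\mathcal Y_0\times\mathbb Z^n$, with $\mathcal Y_0$ a standard Borel space, such that:

- (a) The $p_x$ have densities with respect to a fixed measure, and $x\mapsto\sqrt{p_x}\in L^2$ is $C^1$.
- (b) The fourth moment of the $\mathbb Z^n$-component under $p_x$ is locally bounded in $x$.
- (c) For some probability measure $\bar p$, the relative entropy $D(p_x\|\bar p)$ is locally bounded in $x$.

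The set $\mathcal Y$ may be discrete. Every $\mathbb Z^n$-invariant space on $\tilde X$ gives a periodic channel $p_x=\mathcal L(x,\cdot)\mu$.

We write $\mathbb E_x$ for expectation under $p_x$, and $J=4\int d\sqrt{p_x}\otimes d\sqrt{p_x}$. If $g\ge J$ is a Riemannian metric and $b$ is a bounded function on $\mathcal Y$, the Schwarz inequality gives the *Cramér–Rao inequality*
$$|d_x\mathbb E_xb|_g\le(\mathbb E_xb^2)^{1/2}. \tag{2.2}$$

A *prior* is a probability measure $\rho$ on $X$ with bounded density. Draw a point from $\rho$, lift it to $x\in\tilde X$, draw $y$ from $p_x$, and translate the pair so that $y\in\mathcal Y_0\times\{0\}$. This defines random variables $(\mathbf x,\mathbf y)$ whose law is affine in $\rho$. We denote differential entropy relative to $\mathrm{vol}_g$ by $\mathcal H_g$. By (b) and (c), the conditional entropy $\mathcal H_g(\mathbf x|\mathbf y)$ is finite and bounded above uniformly in $\rho$. It is concave in $\rho$.

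For $f$ of period $a$, let $\hat f(y)=\mathbb E[f(\mathbf x)\,|\,\mathbf y=y]$, extended to $\mathcal Y$ with the same period. We set
$$\mathcal E_\rho(f)=\int_X|df|_g^2\,d\rho,\qquad\mathrm{mmse}_\rho(f)=\mathbb E\,|f(\mathbf x)-\hat f(\mathbf y)|^2 .$$

Let $\nu$ be a smooth positive measure on $X$. Let $\nu_y$ be the conditional law of $\mathbf x$ given $y$ for the prior $\nu/\nu(X)$, extended equivariantly. The curvature of the channel relative to $\nu$ is
$$\kappa=c_n+e-\tfrac12\log\det{}_{g_0}J,\qquad e(x)=\mathbb E_x\log\frac{d\nu_y}{d\mathrm{vol}_0}(x). \tag{2.3}$$
For a space we take $\nu=\mu$. Then $\nu_y=\mathcal L(\cdot,y)\mu$, and (2.3) is (1.2). In all our applications of (2.3), the *entropy term* $e$ is continuous.

### 2.3. Gaussian Observations

To *observe $f$ with strength $\sigma$* means to append $z=\sqrt\sigma f(x)+W$ to the output, where $W$ is an independent standard Gaussian vector. This gives another periodic channel, with Fisher metric $J+\sigma\,df^2$, where $df^2=\sum_idf_i\otimes df_i$. One may also observe a single component of $f$. The formula of Guo, Shamai and Verdú [GSV] states that
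$$\mathcal H_g(\mathbf x|\mathbf y,\mathbf z)=\mathcal H_g(\mathbf x|\mathbf y)-\frac12\int_0^\sigma\mathrm{mmse}^s_\rho(f)\,ds, \tag{2.4}$$
where the superscript refers to the channel in which $f$ is observed with strength $s$.

**Lemma 2.2.** *On the laws of pairs $(U,Y)$ with $\mathbb E|U|^4\le C$, the quantity $\mathbb E|U-\mathbb E[U|Y]|^2$ is uniformly continuous in total variation, with a modulus depending only on $C$.*

*Proof.* Truncating $U$ at radius $r$ changes the square root of this quantity by at most $\sqrt C/r$. For $|U|\le r$, the quantity is an infimum of expectations of functions bounded by $4r^2$. ∎

## 3. A Sharp Entropy Inequality

**Theorem 3.1.** *For every periodic channel and every smooth Riemannian metric $g\ge J$ on $X$,*
$$\sup_\rho\ \mathcal H_g(\mathbf x|\mathbf y)\ge\frac n2\log(2\pi e).$$

Equality holds for the Gaussian vacuum.

A *state* consists of the following data:

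- a channel obtained from the given one by observing finitely many smooth maps $f_j$ with strengths $\sigma_j$;
- the correspondingly enlarged metric, obtained by adding $\sum\sigma_j\,df_j^2$ and again denoted by $g$;
- a smooth map $Z$ of some period $a>0$ with $dZ^2\le g$.

The initial state has no observations and $Z=a_0F$ with $a_0$ small. For $\varepsilon\in(0,1]$ we put
$$\Theta(\rho)=\mathcal H_g(\mathbf x|\mathbf y)+\varepsilon\big(\mathcal H_g(\rho)-n\log a\big),\qquad\Theta^*=\sup_\rho\Theta(\rho).$$
Here $\mathbf y$ includes all observations.

### 3.1. A Rough Lower Bound

We use the following theorem of Liokumovich, Lishak, Nabutovsky and Rotman, which extends a theorem of Guth; see Papasoglu [Pa] for a short proof and references. *There is $\epsilon_n>0$ with the following property. If all unit balls of a compact metric space have $n$-dimensional Hausdorff content at most $\epsilon_n$, then the space maps continuously to an $(n-1)$-complex with fibers of diameter at most one.*

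**Lemma 3.2.** *There is $C_0$, depending only on the initial data, such that $\Theta^*\ge-C_0$ for every state with $a\ge100$.*

*Proof.* View $Z$ as a 1-Lipschitz map to $\mathbb R^n/a\mathbb Z^n$. This torus contains $m\ge ca^n$ disjoint balls of radius $20$. Let $B_r$ be the concentric balls in one of them, and let $S=Z^{-1}(\bar B_{10})$.

Suppose that $S$ satisfies the hypothesis of the quoted theorem. Then $S$ has a finite open cover of multiplicity at most $n$ by sets of diameter less than $3$. Averaging values of $Z$ with a subordinate partition of unity gives a map $Z'$ on $S$ with $|Z'-Z|\le3$, whose image lies in finitely many $(n-1)$-simplices. Interpolate linearly between $Z'$ on $Z^{-1}(B_5)$ and $Z$ near the boundary of $S$. The resulting map on $X$ is homotopic to $Z$ and misses a point of $B_1$. This contradicts our assumption on $F$.

Hausdorff content is bounded by a multiple of volume. We thus obtain disjoint sets $A_1,\dots,A_m$ of volume at least $c$, each contained in a unit ball. Let $\rho$ be the average of their uniform distributions. Then $\mathcal H_g(\rho)\ge n\log a-C$.

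Conditioning in addition on the lift of the set $A_i$ which contains $\mathbf x$ can only decrease entropy. Hence $\mathcal H_g(\mathbf x|\mathbf y)$ is at least the average of $\log\mathrm{vol}_g(A_i)-I_i$. Here $I_i$ is the mutual information between a uniform point of one lift of $A_i$ and the output. We may choose these lifts in a fixed bounded set, so the original channel contributes at most a constant to $I_i$ by (c). The map $(\sqrt{\sigma_j}f_j)_j$ is 1-Lipschitz, so the Gaussian observations contribute at most $\frac12$. ∎

### 3.2. Almost Flat States

**Lemma 3.3.** *For every $\alpha>0$ there is $\eta=\eta(n,\alpha)\in(0,1)$ with the following property. If, in some state, every smooth $f$ of period $a$ satisfies $\sup|df|^2>n-\eta$, then $\Theta^*\ge c_n-\alpha$.*

*Proof.* The continuous functions which dominate some $|df|^2$ form a convex set. This set is disjoint from the open convex set $\{u<n-\eta\}$. The Hahn–Banach theorem therefore gives a probability measure $\lambda$ with $\int|df|^2d\lambda\ge n-\eta$ for all $f$ of period $a$. The heat semigroup preserves periods and satisfies $|de^{s\Delta}f|^2\le e^{Cs}e^{s\Delta}|df|^2$. For small $s$, the smooth positive prior $\rho=e^{s\Delta}\lambda$ thus satisfies $\mathcal E_\rho(f)\ge n-2\eta$ for all $f$ of period $a$.

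Let $f$ be the smooth minimizer of $\mathcal E_\rho$ among maps of period $a$, and let $A=(\langle df_i,df_j\rangle)_{ij}$. Then
$$\mathcal E_\rho(f)\le\mathcal E_\rho(Z)\le n,\qquad\int|df-dZ|^2d\rho=\mathcal E_\rho(Z)-\mathcal E_\rho(f)\le2\eta .$$
The Gram matrix of $dZ$ is at most $\mathbb 1$, and its mean trace is at least $n-2\eta$. Consequently $\int\|A-\mathbb 1\|\,d\rho\le C\sqrt\eta$. With $\vartheta=\eta^{1/4}$, the set $S=\{\|A-\mathbb 1\|\le\vartheta\}$ has $\rho(S)\ge1-C\vartheta$.

We estimate $\Theta(\rho_S)$, where $\rho_S$ is $\rho$ conditioned on $S$. All entropies below refer to $\rho_S$. On $S$, the map $f$ is a local diffeomorphism with Jacobian at most $(1+\vartheta)^{n/2}$. Hence
$$\mathcal H_g(\mathbf x|\mathbf y)\ge\mathcal H(f(\mathbf x)|\mathbf y)-C\vartheta,\qquad\mathcal H_g(\rho_S)\ge\mathcal H(f(\mathbf x)\bmod a)-C\vartheta, \tag{3.1}$$
where $\mathcal H$ is entropy relative to Lebesgue measure.

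Let $b(z,y)\in\mathbb R^n$ be bounded together with its first two $z$-derivatives, and invariant under $(z,y)\mapsto(z+ak,y+k)$. Then $x\mapsto\mathbb E_x\,b(f(x),y)$ is a $C^1$ map on $X$. Testing the Euler–Lagrange equation of $f$ with this map and using (2.2), we obtain
$$\mathbb E\operatorname{tr}(A\,\partial_zb)\le\mathcal E_\rho(f)^{1/2}(\mathbb E|b|^2)^{1/2}\le\sqrt n\,(\mathbb E|b|^2)^{1/2}, \tag{3.2}$$
with expectations taken for the prior $\rho$.

Let $\gamma_r$ be the Gaussian conditioned on the ball of radius $r$. By the theorem of Brenier and McCann [V], there are convex $r$-Lipschitz functions $u_y$ on $\mathbb R^n$ whose gradients transport the law of $f(\mathbf x)$, given $\mathbf y=y$ and $\mathbf x\in S$, to $\gamma_r$. By uniqueness and stability, the gradients can be chosen measurable in $y$. The Monge–Ampère equation for the Alexandrov Hessian gives
$$\mathbb E[\log\det D^2u_{\mathbf y}(f(\mathbf x))\,|\,S]=\mathcal H(\gamma_r)-\mathcal H(f(\mathbf x)|\mathbf y).$$

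Apply (3.2) to mollifications of $\nabla u_y$, extended invariantly from $\mathcal Y_0\times\{0\}$. The integrand on the left is non-negative, so we may discard the complement of $S$. On $S$ the conditional laws are absolutely continuous, and we may remove the mollification by Fatou's lemma. The inequality of arithmetic and geometric means and Jensen's inequality then yield
$$(1-\vartheta)\,\rho(S)\;n\,\exp\frac{\mathcal H(\gamma_r)-\mathcal H(f(\mathbf x)|\mathbf y)}n\le\sqrt n\,\big(n+r^2\rho(X\setminus S)\big)^{1/2}.$$
Taking first $r$ large and then $\eta$ small, we get $\mathcal H(f(\mathbf x)|\mathbf y)\ge c_n-\alpha/3$.

Finally, by [C1] there is a convex function $u$, with $\nabla u(z)-z$ periodic, whose gradient transports the law of $f(\mathbf x)\bmod a$ given $S$ to the uniform measure on the torus. Test the equation of $f$ with mollifications of $\nabla u(z)-z$, evaluated at $z=f(x)$. This gives $\mathbb E\operatorname{tr}(A\,D^2u)=\mathbb E\operatorname{tr}A\le n$ for the mollified function. The same argument as before shows that
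$$\mathcal H(f(\mathbf x)\bmod a)\ge n\log a+n\log\big((1-\vartheta)\rho(S)\big).$$
Together with (3.1), this proves the lemma. ∎

### 3.3. Choosing the Next Observation

**Lemma 3.4.** *There is $K=K(n,\varepsilon,\eta)$ with the following property. Suppose that some smooth map of period $a$ satisfies $\sup|df|^2\le n-\eta$. Then for every prior $\rho$ there is a smooth $f$ of period $a$ with*
$$\sup|df|\le K,\qquad(1+\varepsilon)\,\mathcal E_\rho(f)-\mathrm{mmse}_\rho(f)\le\varepsilon\,(n-\eta/2). \tag{3.3}$$

*Proof.* Fix $\beta>0$ with $(1+\beta)^2n\le n+\varepsilon\eta/8$. Given $f$, set $L=\sup|df|$ and $t=L/\beta$. Choose a smooth odd function $\psi$ with $\psi(s)=s$ for $|s|\le t$, with $0\le\psi'\le1$, and constant for $|s|\ge2t$. Applying $\psi$ to each component, define
$$f^+(x)=f(x)-\mathbb E_x\,\psi\big(f(x)-\hat f(y)\big).$$
This is a $C^1$ map of period $a$. Differentiating and using (2.2), we find
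$$|df^+|\le L\,p_x\big(|f(x)-\hat f|>t\big)+\big(\mathbb E_x|\psi(f(x)-\hat f)|^2\big)^{1/2}.$$
The right side is at most $L+2\sqrt n\,t$. By Markov's inequality, it is also at most $(1+\beta)(\mathbb E_x|f(x)-\hat f|^2)^{1/2}$. Therefore
$$\sup|df^+|\le(1+2\sqrt n/\beta)\,L,\qquad\mathcal E_\rho(f^+)\le(1+\beta)^2\,\mathrm{mmse}_\rho(f).$$

Start with the map given by the hypothesis. If $\mathrm{mmse}_\rho(f)\ge\mathcal E_\rho(f)-\varepsilon\eta/2$, we stop, and the second inequality in (3.3) holds because $\mathcal E_\rho(f)\le n-\eta$. Otherwise we replace $f$ by a smooth $C^1$-approximation of $f^+$, which lowers $\mathcal E_\rho$ by at least $\varepsilon\eta/4$. The procedure stops after at most $4n/(\varepsilon\eta)$ steps, and this bounds $\sup|df|$. ∎

### 3.4. Proof of the Inequality

*Proof of Theorem 3.1.* Suppose that the supremum is at most $c_n-3\alpha$ with $\alpha>0$. Since $\mathcal H_g(\rho)\le\log\mathrm{vol}_g(X)$, we can fix $\varepsilon$ such that $\Theta^*\le c_n-2\alpha$ in the initial state. Take $\eta$ from Lemma 3.3 and $K$ from Lemma 3.4. Fix a large number $T$ and put $\sigma=T/m$ with $m\in\mathbb N$. We construct $m$ further states such that each step lowers $\Theta^*$ by at least $\varepsilon\eta\sigma/8$. Error terms refer to $m\to\infty$ with $T$ fixed.

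In the current state $\Theta^*<c_n-\alpha$, so Lemma 3.3 shows that Lemma 3.4 applies. Choose $\rho$ with $\Theta(\rho)\ge\Theta^*-\sigma$, and choose $f$ satisfying (3.3). Observe $f$ with strength $\sigma$, and set
$$g^+=g+\sigma\,df^2,\qquad Z^+=\frac{Z+\sigma f}{\sqrt{1+\sigma}},\qquad a^+=\sqrt{1+\sigma}\;a .$$
The Schwarz inequality gives $(dZ^+)^2\le g^+$, so this is again a state.

Throughout the construction, $g$ is at most $e^{TK^2}$ times the initial metric, and $a\le a_0e^{T/2}$. After adding a constant to $f$, we therefore have $|f-aF|\le C(T)$. By (b), $\mathbb E|f(\mathbf x)|^4\le C(T)$ for all priors and all steps. For $s\le\sigma$, the laws of $(f(\mathbf x),\mathbf y,\sqrt sf(\mathbf x)+W)$ and $(f(\mathbf x),\mathbf y,W)$ differ by $O(\sqrt\sigma)$ in total variation. Moreover, $\log(d\mathrm{vol}_{g^+}/d\mathrm{vol}_g)\le\frac\sigma2|df|^2$. Thus (2.4) and Lemma 2.2 give, for every prior $\rho'$,
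$$\Theta^+(\rho')\le\Theta(\rho')+\frac\sigma2\Big((1+\varepsilon)\,\mathcal E_{\rho'}(f)-\mathrm{mmse}_{\rho'}(f)-\varepsilon n\Big)+o(\sigma), \tag{3.4}$$
uniformly in $\rho'$ and in the step.

If $\Theta(\rho')\le\Theta^*-(K^2+1)\sigma$, then (3.4) gives $\Theta^+(\rho')\le\Theta^*-\sigma+o(\sigma)$. Otherwise, concavity of conditional entropy and Pinsker's inequality show that
$$\frac\varepsilon8\|\rho-\rho'\|_{L^1}^2\le\Theta\Big(\frac{\rho+\rho'}2\Big)-\frac{\Theta(\rho)+\Theta(\rho')}2\le(K^2+1)\,\sigma .$$
By Lemma 2.2 we may then replace $\rho'$ by $\rho$ in the bracket of (3.4). Now (3.3) gives $\Theta^+(\rho')\le\Theta^*-\varepsilon\eta\sigma/4+o(\sigma)$. For large $m$, the required decrease holds in both cases.

In the final state, $\Theta^*\le c_n-\varepsilon\eta T/8$ and $a\ge a_0e^{T/4}$. For large $T$ this contradicts Lemma 3.2. ∎

### 3.5. Consequences for the Curvature

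Let $\nu$ be as in (2.3), with continuous entropy term. For a bounded function $u$ on $X$, define
$$\mathcal D(u)=\nu(X)\;\mathbb E\operatorname{Var}_{\nu_{\mathbf y}}(u),$$
where the expectation refers to the prior $\nu/\nu(X)$.

**Corollary 3.5.** *For every bounded measurable function $k\le\kappa$,*
$$\inf\Big\{\mathcal D(u)+\int_Xk\,u^2\,d\nu\ \Big|\ \int_Xu^2\,d\nu=1\Big\}\le0 .$$
*In particular, $\kappa$ is not everywhere positive.*

*Proof.* Let $\kappa_g$ be (2.3) with $J$ replaced by a smooth metric $g\ge J$. For the prior $u^2\nu$ with $u\ge0$, the conditional law of $\mathbf x$ is $u^2\nu_y/\nu_y(u^2)$. Hence
$$\mathcal H_g(\mathbf x|\mathbf y)=c_n-\int\kappa_g\,u^2\,d\nu-\nu(X)\,\mathbb E\int u^2\log\frac{u^2}{\nu_{\mathbf y}(u^2)}\,d\nu_{\mathbf y}.$$
If $\nu_y(u^2)=1$, Jensen's inequality gives
$$\nu_y(u^2\log u^2)\ge-2\log\nu_y(u)\ge1-\nu_y(u)^2 .$$
By homogeneity, $\mathcal H_g(\mathbf x|\mathbf y)\le c_n-\int\kappa_gu^2d\nu-\mathcal D(u)$.

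Apply Theorem 3.1 and let $g\to J$ uniformly. Then $e^{-2\kappa_g}\to e^{-2\kappa}$ uniformly, so that $\kappa_g\ge k-o(1)$. This proves the inequality. The last assertion follows because $e^{-2\kappa}$ is continuous and $X$ is compact. ∎

## 4. Curvature near the Vacuum

We write $\kappa_\sigma$ for the curvature (2.3), relative to $\mu$, after a smooth real-valued Lipschitz function $f$ has been observed with strength $\sigma\le1$.

**Lemma 4.1.** *(i) Let two spaces satisfy (2.1) with the same constants. Suppose that the measures $P$ and the functions $f$ agree on a ball of radius $\Lambda$ around $x$, on which the background metrics are comparable. Then $\mu$, $J$, their derivatives, and the entropy terms at $x$ differ by $O(e^{-c\Lambda^2})$, uniformly in $\sigma$.*

*(ii) Where $J\ge cg_0$, one has $|\kappa_\sigma-\kappa|\le C\sigma$.*

*Proof.* (i) For $\mu$ and $J$ this follows directly from (2.1). With $Q$ as in (2.1), the entropy term is
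$$\mathbb E_x\log\frac{Q(x,y)^2\,\gamma(W)}{\int Q(x',y)^2\,\gamma\big(W+\sqrt\sigma\,(f(x)-f(x'))\big)\,d\mathrm{vol}_0(x')}.$$
The denominator lies between $c\,e^{-C(d(x,y)^2+W^2)}$ and $C$. Where $d(x,y)+|W|\le c'\Lambda$ with $c'$ small, the two denominators therefore have ratio $1+O(e^{-c\Lambda^2})$. The remaining region contributes a Gaussian tail.

(ii) With $\Delta=f(x')-f(x)$, we have
$$\kappa_\sigma-\kappa=-\mathbb E_x\log\int e^{\sqrt\sigma W\Delta-\sigma\Delta^2/2}\,d\nu_y(x')-\tfrac12\log(1+\sigma|df|_J^2).$$
By Jensen's inequality, the first term lies between $0$ and $\frac\sigma2\mathbb E_x\int\Delta^2d\nu_y\le C\sigma$. ∎

Now consider $P=\gamma(\xi)\,e^{v(x,\xi)}\,dx\,d\xi$ on $\mathbb R^n$, where $\xi=y-x$ and $\|v\|_{C^4}$ is small. We observe a linear function $b\cdot x$, with $|b|\le2$, at strength $\theta^2\le1$. The output is $Bx+\omega$, where $Bx=(x,\theta\,b\cdot x)$ and $\omega=(\xi,W)$. Put $B^+=(B^TB)^{-1}B^T$ and regard $v$ as a function of $(x,\omega)$.

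**Lemma 4.2.** *Let $\omega,\omega'$ be independent standard Gaussians and $\zeta=B^+(\omega'-\omega)$. Then*
$$\kappa_{\theta^2}(0)=-\int_0^1(1-s)\,\mathbb E\big[\partial_x^2v(s\zeta,\omega)(\zeta,\zeta)\big]\,ds+O(\|v\|^2_{C^4}). \tag{4.1}$$
*The same error bound holds after differentiating twice in $\theta$. If $\theta=0$ and $\partial_x^2v$ is the constant Hessian of $w(x)-\frac12h_x(\xi,\xi)$ for quadratic polynomials $w$ and $h$, the main term equals*
$$-\Delta w+\tfrac12\Delta\operatorname{tr}h+\tfrac12\partial_i\partial_jh_{ij}. \tag{4.2}$$

*Proof.* Let $\langle\cdot\rangle$ be the average over $\omega$ with weight $\gamma(\omega)e^{v(0,\omega)}$, and let $\omega^\parallel=BB^+\omega$. By Bayes' rule, (2.3) becomes
$$\begin{aligned}\kappa_{\theta^2}(0)=\frac n2&+\Big\langle-\tfrac12|\omega^\parallel|^2+v(0,\omega)-\log\mathbb E_{\omega'}\,e^{v(-\zeta,\;\omega-\omega^\parallel+\omega'^\parallel)}\Big\rangle\\&-\tfrac12\log\det\Big((B^TB)^{-1}\operatorname{Cov}_{\langle\cdot\rangle}\big(B^T\omega-B^T\nabla_\omega v+\partial_xv\big)\Big).\end{aligned}$$
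This expression vanishes for $v=0$. Taylor expansion in $v$ leaves a quadratic remainder, also after two $\theta$-derivatives.

We compute the linear terms. Exchanging $\omega^\parallel$ and $\omega'^\parallel$, the first line contributes
$$-\tfrac12\operatorname{Cov}(v,|\omega^\parallel|^2)+\mathbb E\,[v(0,\omega)-v(\zeta,\omega)].$$
Gaussian integration by parts gives $\mathbb E[\omega^\parallel\cdot\nabla_\omega v]=\operatorname{Cov}(v,|\omega^\parallel|^2)$. Hence the second line contributes
$$\tfrac12\operatorname{Cov}(v,|\omega^\parallel|^2)-\mathbb E\,[B^+\omega\cdot\partial_xv(0,\omega)].$$
The sum is $\mathbb E[v(0,\omega)-v(\zeta,\omega)+\zeta\cdot\partial_xv(0,\omega)]$, which is the main term of (4.1). For $\theta=0$ we have $\mathbb E[\zeta^i\zeta^j\,|\,\xi]=\delta^{ij}+\xi^i\xi^j$, and Wick's formula gives (4.2). ∎

## 5. A Positive Mass Theorem at Finite Range

### 5.1. Asymptotic Flatness and the Total Mass

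Let $n\ge3$ and $\tau>\max\{\frac{n-2}2,\,n-3\}$. This includes the Schwarzschild decay rate $\tau=n-2$. Let $N$ be connected and, outside a compact set, diffeomorphic to the complement of a ball in $\mathbb R^n$. We take $g_0$ Euclidean on this end. We write $N_R$ for $N$ with the region $|x|>R$ removed, and $\langle x\rangle\ge1$ for a function equal to $|x|$ far out. Lengths are measured in units of the range of the Lagrangian.

**Definition 5.1.** The space is *asymptotically flat* if $P=e^{-U}\mathrm{vol}_0\otimes\mathrm{vol}_0$, where $U$ has the following properties.

- (i) $U\ge cd^2-C$, and $U$ and each of its derivatives are bounded by polynomials in $d$.
- (ii) For large $|x|$ and $|\xi|\le\log|x|$,
$$U(x,x+\xi)=\tfrac12g_x(\xi,\xi)+\tfrac n2\log2\pi-\log\det g_x+\phi(x)+r(x,\xi),\qquad g=\mathbb 1+h,$$
where, with constants depending on the multi-indices,
$$|\partial^\alpha h|+|\partial^\alpha\phi|\le C|x|^{-\tau-|\alpha|},\qquad|\partial_x^\alpha\partial_\xi^\beta r|\le C|x|^{-\tau-1-|\alpha|}(1+|\xi|)^C .$$

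Its *total mass* is
$$\mathfrak M=\lim_{R\to\infty}\int_{|x|=R}\big(\partial_jh_{ij}-\partial_ih_{jj}+2\partial_i\phi\big)\frac{x^i}{R}\,dS. \tag{5.1}$$

We shall lower $\tau$ slightly, finitely many times, to absorb logarithms. We may also assume that $\tau<n-2$.

**Lemma 5.2.** *On the end, $J=g+O(|x|^{-\tau-1})$ and $\mu=e^{-\phi}(1+O(|x|^{-\tau-1}))\,\mathrm{vol}_g$, where each derivative gains a factor $|x|^{-1}$. Moreover,*
$$2\kappa=\partial_i\partial_jh_{ij}-\Delta\operatorname{tr}h+2\Delta\phi+O\big(|x|^{-\tau-3}+|x|^{-2\tau-2}\big). \tag{5.2}$$
*If the observed function equals $x^1$ outside a compact set, then for large $|x|$,*
$$|\kappa_\sigma-\kappa|\le C\sigma^{3/4}|x|^{-\tau-2}. \tag{5.3}$$

*Proof.* The statements on $J$ and $\mu$ follow by Gaussian integration over $|\xi|\le\log|x|$. The complementary region contributes $O(|x|^{-\infty})$.

Fix a point $x_0$ far out and put $\Lambda=\frac1{10}\log|x_0|$. Choose affine coordinates centered at $x_0$ in which $g_{x_0}=\mathbb 1$, and divide $P$ by a constant. On the ball of radius $2\Lambda$ we then have $P=\gamma(\xi)e^v\,dx\,d\xi$. Up to powers of $\Lambda$, the function $v$ and its derivatives are $O(|x_0|^{-\tau-1})$, and $\partial_x^jv=O(|x_0|^{-\tau-j})$ for $j\ge2$.

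Cut off $v$ symmetrically outside the ball of radius $\Lambda$. By Lemma 4.1(i), this changes $\kappa_\sigma(x_0)$ by $O(|x_0|^{-\infty})$. Lemma 4.2, with $w=\operatorname{tr}h-\phi$, now gives (5.2).

For the cut-off space, $\kappa_{\theta^2}$ is even in $\theta$, and by Lemma 4.2 its second $\theta$-derivative is $O(|x_0|^{-\tau-2})$. The values of $\kappa_\sigma-\kappa$ for the two spaces differ by $O(|x_0|^{-\infty})$, and also by at most $C\sigma$ in view of Lemma 4.1(ii). Combining these bounds gives (5.3). ∎

The error in (5.2) is integrable. Hence, if $\kappa\ge0$, the limit (5.1) exists in $(-\infty,\infty]$. By Lemma 5.2, it is the weighted ADM mass (see [BO]) of the Fisher metric and the measure $\mu$, up to normalization.

### 5.2. Gluing into a Periodic Vacuum

For large $R$, let $X_R$ be the torus $\mathbb R^n/10R\,\mathbb Z^n$ with the ball of radius $3R$ replaced by $N_{3R}$. Extend the coordinates of the end to a smooth map $\iota:N\to\mathbb R^n$. It induces a map $\iota:\tilde X_R\to\mathbb R^n$ of period $10R$, and $F=\iota/10R$ has degree one modulo two. The metric $g_0$ extends to $X_R$. We extend $\langle x\rangle$ so that it is comparable to $R$ outside $N_R$.

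Let $\chi=\chi_0(|x|/R)$ be a cutoff which equals one on $N_R$ and vanishes outside $N_{2R}$. Put $U_0=\frac12|\iota x-\iota y|^2+\frac n2\log2\pi$. Define
$$U_R=U_0+\chi(x)\chi(y)\,(U-U_0)$$
if $x$ and $y$ lie in the same copy of $N_{3R}$, and $U_R=U_0$ otherwise. This defines a periodic space, with measure $\mu_R$ and curvature $\kappa_R$.

Conditions (i) and (ii) of Definition 5.1 hold uniformly in $R$. In (ii), the tensor $h$ and the function $\phi-\log\det g$ are multiplied by $\chi^2$. By Lemma 4.1(i),
$$e^{-2\kappa_R}=e^{-2\kappa}+O(R^{-\infty}),\qquad\mu_R=(1+O(R^{-\infty}))\,\mu\qquad\text{on }N_{R/2}. \tag{5.4}$$
Outside $N_{R/2}$ we apply (5.2) and the divergence theorem. If $\mathfrak M$ is finite, this gives
$$|\kappa_R|\le CR^{-\tau-2}\ \text{ on }X_R\setminus N_{R/2},\qquad\lim_{R\to\infty}\int_{X_R\setminus N_{R/2}}\kappa_R\,d\mu_R=-\frac{\mathfrak M}2 . \tag{5.5}$$

Fix $\tau'\in(\frac{n-2}2,\tau)$ and set $\|k\|=\sup\langle x\rangle^{2+\tau'}|k|$. In the next lemma, a component of a map of period $10R$, with Lipschitz constant independent of $R$, may be observed with strength $\sigma\in[0,1]$. We denote the resulting curvature by $\kappa_{R,\sigma}$.

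**Lemma 5.3.** *There are $c_1,C>0$, independent of $R$ and $\sigma$, such that every measurable $k\le\kappa_{R,\sigma}$ with $\|k\|\le c_1$ satisfies*
$$\int_{X_R}k\,d\mu_R\le C\|k\|^2 .$$

*Proof.* The form $\mathcal D(u)$ is an integral of $(u(x)-u(x'))^2$, where $x$ and $x'$ are drawn independently from the same conditional law. By Definition 5.1(i), its kernel is bounded below on $\{d(x,x')\le1\}$, uniformly in $R$ and $\sigma$. Mollifying $u$ at a fixed small scale, we can therefore write $u=u_1+u_2$ with
$$\|\nabla u_1\|_2^2+\|u_2\|_2^2\le C\,\mathcal D(u).$$

Let $\bar u$ be the mean of $u_1$ on $X_R\setminus N_R$. We use the Poincaré inequality on this region, and Hardy's inequality on $N$ for the function $\chi\cdot(u_1-\bar u)$. This gives
$$\int\langle x\rangle^{-2}(u-\bar u)^2\,d\mu_R\le C\,\mathcal D(u).$$
Since $2\tau'+2>n$, we also have $\int\langle x\rangle^2k^2d\mu_R\le C\|k\|^2$. Expanding $u^2$ around $\bar u$, we conclude for small $c_1$ that
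$$\mathcal D(u)+\int k\,u^2\,d\mu_R\ge\bar u^2\Big(\int k\,d\mu_R-C\|k\|^2\Big)+\tfrac12\mathcal D(u).$$
Moreover, $\int u^2d\mu_R\le C_R(\bar u^2+\mathcal D(u))$. If the bracket were positive, this would contradict Corollary 3.5. ∎

### 5.3. Statement and Proof of Positivity

**Theorem 5.4 (Positive mass theorem).** *Let $(N,\mu,\mathcal L)$ be asymptotically flat with $\kappa\ge0$. Then $\mathfrak M\ge0$. If $\mathfrak M=0$, then $\kappa$ vanishes identically.*

*Proof.* We may assume that $\mathfrak M$ is finite. Let $k_0$ be continuous and compactly supported with $0\le k_0\le\min(\kappa,1)$, and let $s>0$ be small. Define
$$k=sk_0-R^{-n-1}\ \text{ on }N_{R/2},\qquad k=\kappa_R\ \text{ on }X_R\setminus N_{R/2}.$$
By (5.4) and (5.5), we have $k\le\kappa_R$ for large $R$, and $\|k\|\le Cs+o(1)$. Letting $R\to\infty$ in Lemma 5.3, with $\sigma=0$, gives
$$\frac{\mathfrak M}2\ge s\int_Nk_0\,d\mu-Cs^2 .$$
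The choice $k_0=0$ and the limit $s\to0$ show that $\mathfrak M\ge0$. If $\kappa$ is positive somewhere, we can choose $k_0\ne0$, and small $s$ gives $\mathfrak M>0$. ∎

## 6. Rigidity

**Theorem 6.1.** *Let $(N,\mu,\mathcal L)$ be asymptotically flat with $\kappa\ge0$ and $\mathfrak M=0$. Then there is a diffeomorphism $N\to\mathbb R^n$ under which $\mu$ is Lebesgue measure and $\mathcal L(x,y)=\gamma(x-y)$.*

*Proof.* By Theorem 5.4, $\kappa\equiv0$. Hence $J$ is a Riemannian metric, and it is asymptotically flat by Lemma 5.2. Let $\Delta_\mu=\operatorname{div}_\mu\nabla^J$. The Fredholm theory in weighted spaces [B] and the maximum principle give functions $f_1,\dots,f_n$ with
$$\Delta_\mu f_i=0,\qquad f_i-x^i=O(|x|^{1-\tau}),$$
where each derivative gains a factor $|x|^{-1}$. Put $V_i=\nabla^Jf_i$ and $\hat f_i(y)=\int f_i(x)\mathcal L(x,y)\,d\mu(x)$. We first show that
$$V_i\log\mathcal L(x,y)=\hat f_i(y)-f_i(x), \tag{6.1}$$
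where $V_i$ acts on $x$.

Take $i=1$. For large $\varrho$, use a cutoff on the scale $\varrho$ to obtain a function $f$ which equals $f_1$ on $N_\varrho$ and $x^1$ outside $N_{2\varrho}$. Then $\|\Delta_\mu f\|_2\to0$ as $\varrho\to\infty$. For $R\gg\varrho$, the function $f$ extends to $\tilde X_R$ as the first component of a map of period $10R$. We observe it with strength $\sigma$.

By (5.4) and (5.5), both $\|\kappa_R\|$ and $\int\kappa_R\,d\mu_R$ tend to zero. Lemma 4.1(ii) and (5.3) then give $\|\kappa_{R,\sigma}\|\le C_\varrho\sigma^{3/4}+o(1)$. For small $\sigma$, Lemma 5.3 yields
$$\limsup_{R\to\infty}\int(\kappa_{R,\sigma}-\kappa_R)\,d\mu_R\le C_\varrho\,\sigma^{3/2}. \tag{6.2}$$

We now compute the left side. Let $J_s=J_R+s\,df^2$, where $J_R$ is the Fisher metric of the periodic space, and let $V^s=\nabla^{J_s}f$. By (2.3) and (2.4), the integral in (6.2) equals $\frac12\int_0^\sigma G_s\,ds$, where
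$$G_s=\int\Big(\mathbb E_x\big(f(x)-\hat f(y,z)\big)^2-|df|^2_{J_s}\Big)\,d\mu_R .$$
Here $\hat f(y,z)$ is the conditional mean at strength $s$. Integration by parts on $X_R$, as in the proof of the van Trees inequality, gives
$$G_s=\int\mathbb E_x\Big(f(x)-\hat f(y,z)+V^s\log p_x(y,z)+\operatorname{div}V^s\Big)^2d\mu_R-\int(\operatorname{div}V^s)^2\,d\mu_R, \tag{6.3}$$
with divergences taken relative to $\mu_R$.

We have $V^s=V^0/(1+s|df|_{J_R}^2)$. The quantities $\operatorname{div}V^0$ and $\nabla|df|_{J_R}^2$ are $O(\langle x\rangle^{-\tau-1})$, uniformly in $R$. Hence the last integral in (6.3) tends to $\|\Delta_\mu f\|_2^2$ as $R\to\infty$ and $s\to0$. In the first integral, restrict $x$ and $y$ to a compact set $\Omega\subset N$ and apply Fatou's lemma. Dividing (6.2) by $\sigma$ and letting $\sigma\to0$, we obtain
$$\iint_{\Omega\times\Omega}\Big(f(x)-\hat f(y)+(\nabla^Jf)\log\mathcal L(x,y)+\Delta_\mu f(x)\Big)^2dP\le\|\Delta_\mu f\|_2^2 .$$
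Letting $\varrho\to\infty$ proves (6.1), because $P$ has positive density.

Next, apply $V_j$ to (6.1) in the variable $y$. Since $\mathcal L$ is symmetric,
$$(V_j\hat f_i)(y)=(V_i\hat f_j)(x)\qquad\text{for all }x,y\in N.$$
So these functions are constant. At infinity, $V_j\to\partial_j$ and $\hat f_i=x^i+o(|x|)$. Following an integral curve of $V_j$ to infinity, we find $V_j\hat f_i=\delta_{ij}$. Thus $\hat f=(\hat f_1,\dots,\hat f_n)$ is a proper local diffeomorphism from the connected manifold $N$ to $\mathbb R^n$, and hence a diffeomorphism.

In these coordinates $V_j=\partial_j$. Since the $V_j$ are divergence free, $\mu$ is a multiple of Lebesgue measure, and the asymptotics show that the factor is one. Differentiating (6.1) gives $\partial_{x^i}\partial_{y^j}\log\mathcal L=\delta_{ij}$. By symmetry,
$$\mathcal L(x,y)=\gamma(x-y)\,w(x)\,w(y)$$
with a positive function $w$, which tends to one at infinity.

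Equation (1.1) now reads $w\,(\gamma*w)=1$. Suppose that $w_+=\sup w>1$. Evaluating the equation at a maximum point shows that $w_-=\inf w<1/w_+$. So the infimum is attained, and at that point $1/w_-=\gamma*w\le w_+$, a contradiction. Therefore $w\le1$. The equation then gives $w\ge1$, so $w\equiv1$. ∎

## 7. Example: Riemannian Manifolds

### 7.1. Scalar Curvature and the ADM Mass

Let $(N,g)$ be a closed Riemannian manifold. Choose a smooth symmetric cutoff $\beta(x,y)$ which equals one near the diagonal and is supported where $d_g^2$ is smooth. Set
$$P_\delta=\beta^2\,e^{-d_g^2/2\delta^2}\,\mathrm{vol}_g\otimes\mathrm{vol}_g . \tag{7.1}$$
This measure lifts to every covering of $N$. In the closed case we put $\langle x\rangle=1$.

We also consider asymptotically flat metrics $g$, with decay as in Definition 5.1. In this case we replace $\beta^2e^{-d_g^2/2\delta^2}$ by $e^{-D/2\delta^2}$. Here $D$ is smooth, symmetric and comparable to $d_g^2$, has derivatives bounded by polynomials in $d_g$, and equals $d_g^2$ for $d_g\le c\langle x\rangle$. After multiplying $P_\delta$ by a constant, Definition 5.1 holds in the coordinates $x/\delta$ with $\phi=0$. Consequently,
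$$\mathfrak M=2(n-1)\,|S^{n-1}|\,\delta^{2-n}\,m_{\rm ADM}(g).$$

**Proposition 7.1.** *In both cases, uniformly in $x$ as $\delta\to0$,*
$$\kappa(x)=\tfrac12\delta^2\,\mathrm{scal}_g(x)+O\big((\delta/\langle x\rangle)^{5/2}\langle x\rangle^{-\tau}\big).$$

*Proof.* After normalization, (2.1) holds uniformly for the background metric $g/\delta^2$. Put $\lambda=\delta/\langle x\rangle$ and $\Lambda=\log(1/\lambda)$. Use normal coordinates of $g/\delta^2$ at the given point, on the ball of radius $2\Lambda$. Let $h$ be the quadratic Taylor term of the metric; its coefficients are $O(\lambda^2\langle x\rangle^{-\tau})$.

The first variation of the energy of a geodesic gives $P_\delta=\mathrm{const}\cdot\gamma(\xi)e^v\,dx'd\xi$, with
$$v(x',\xi)=\tfrac12\operatorname{tr}h_{x'}+\tfrac12\operatorname{tr}h_{x'+\xi}-\tfrac12\int_0^1h_{x'+s\xi}(\xi,\xi)\,ds+O\big(\lambda^3\langle x\rangle^{-\tau}\Lambda^C\big).$$
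The same error bound holds for derivatives. Cut off $v$ and apply Lemmas 4.1 and 4.2 with $w=\operatorname{tr}h$. The main term (4.2) is $\frac12(\partial_i\partial_jh_{ij}-\Delta\operatorname{tr}h)=\frac12\delta^2\mathrm{scal}_g(x)$. ∎

This provides spaces to which Theorem 5.4 applies at finite range. For example, let $g=u^{4/(n-2)}\mathbb 1$ on $\mathbb R^n$, where $-\Delta u=(1+|x|^2)^{-q/2}$ with $q=n+\frac14$ and $u\to1$ at infinity. Then $\tau=n-2$, and $\kappa>0$ everywhere for all small $\delta$.

We also recover the classical theorem.

**Corollary 7.2.** *A closed $n$-manifold with a map to the $n$-torus which is not homotopic to a non-surjective map admits no metric of positive scalar curvature. Complete asymptotically flat manifolds of dimension $n\ge3$ with non-negative integrable scalar curvature have non-negative ADM mass.*

*Proof.* By Proposition 7.1, positive scalar curvature would give a periodic space with $\kappa>0$, contradicting Corollary 3.5. By Lohkamp's reduction [L1], negative mass would produce a metric of positive scalar curvature on a connected sum of a closed manifold with the torus. ∎

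### 7.2. The Brown–York Mass of Nonlocal Fill-Ins

Let $\Omega$ be a compact connected manifold of dimension $n\ge3$ with connected boundary $\Sigma$. Suppose that a metric $g$ with $\mathrm{scal}_g>0$ is given only on a collar $\{0\le t\le4c\}$, where $t$ is the distance to $\Sigma$. Assume that $\Sigma$ has positive outward mean curvature $H$, and that it is isometric to a strictly convex hypersurface of $\mathbb R^n$ with mean curvature $H_0$. The Brown–York mass is a positive multiple of $\int_\Sigma(H_0-H)$.

Fix a cutoff $\beta$ as in (7.1), supported in $\{d_g<c/4\}$, and let $\Omega'=\Omega\setminus\{t<c/2\}$. A *nonlocal fill-in of range $\delta$* is a symmetric measure $P$ on $\Omega'\times\Omega'$ with the following properties:

- its density is the square of a smooth function and is positive on the diagonal;
- it equals $P_\delta$ whenever one of the two points satisfies $t\le3c$.

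Behind the collar, $P$ is otherwise arbitrary. Its curvature is defined on $\Omega\setminus\{t<2c\}$.

**Theorem 7.3.** *If the Brown–York mass of $\Sigma$ is negative, there is $\delta_0>0$, depending only on the collar and on $\beta$, such that no nonlocal fill-in of range $\delta<\delta_0$ has $\kappa>0$ throughout $\Omega\setminus\{t<2c\}$.*

*Proof.* Choose a positive function $H'<H$ with $\int_\Sigma(H_0-H')<0$. By the construction of Shi and Tam [ST, Theorem 2.1 and Lemma 4.2], the exterior of $\Sigma$ carries a scalar flat, asymptotically flat metric which induces the given metric on $\Sigma$, has boundary mean curvature $H'$, and has negative mass.

Apply Lohkamp's reduction [L1] to this exterior, with conformal factors equal to one on $\Sigma$. We obtain a metric of non-negative scalar curvature on the complement of a ball in a torus, and the mean curvature of $\Sigma$ changes arbitrarily little. A further conformal factor $1+sw$, with $\Delta w=-1$, $w|_\Sigma=0$ and $s>0$ small, makes the scalar curvature positive. The mean curvature of $\Sigma$ is still strictly less than $H$. By [BMN, Theorem 5], we can join this metric smoothly to the collar, keeping the scalar curvature positive and leaving $g$ unchanged on $\{t\ge c/4\}$.

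Extend $\beta$ and $P_\delta$ over the added region. By Proposition 7.1, there is $\delta_0$ such that for $\delta<\delta_0$ the curvature $\kappa$ is positive on the added region and on $\{t\le2c\}$. The curvature there involves only $P_\delta$, so $\delta_0$ does not depend on the fill-in. On the rest of $\Omega$, the curvature is that of the fill-in.

Collapsing $\Omega$ to a point gives a map to the torus of degree one modulo two, and the glued measure lifts to the induced cover. By Corollary 3.5, its curvature cannot be positive everywhere. ∎
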